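\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The injectivity radius of hyperbolic curves of given gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how large the thick part of a hyperbolic curve of gonality $d$ can be. The points of injectivity radius at least $R$ make up a proportion $O(d\log(2d)\,e^{-R})$ of the area, and for every fixed $d\ge2$ the order of magnitude $e^{-R}$ is attained. We also show that a closed surface of injectivity radius $\rho$ has gonality at least $(\cosh\rho-1)/(41\rho)$, which doubles the exponent in a theorem of Hwang and To.

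The proof compares two estimates for the capacity of a small subset of the thick part. One comes from a map to $\PP^1$, and the other from averaging over embedded balls. No spectral gap is needed. As applications, we bound the systoles of plane curves and obtain finiteness results for points of low degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\PSL_2(\R)$ be a lattice and let $X=\Gamma\backslash\HH$, with the metric of curvature $-1$. We allow cusps and elliptic points, and write $\overline X$ for the compact Riemann surface obtained by adding the cusps. The \emph{gonality} $\gon X$ is the least degree of a nonconstant holomorphic map $\overline X\to\PP^1$. The \emph{injectivity radius} at the image $x$ of $z\in\HH$ is
\[
\inj(x)=\tfrac12\min_{1\ne\gamma\in\Gamma}\dist(z,\gamma z).
\]
We denote the area of a set $S$ by $|S|$, and we call
\[
X_R=\{x\in X:\inj(x)\ge R\}
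\]
the \emph{$R$-thick part} of $X$. By a \emph{closed surface} we mean an $X$ without cusps or elliptic points. In that case $\rho=\min_x\inj(x)$ is half of the systole $\sys X$, the length of a shortest closed geodesic.

Lower bounds for the gonality are of arithmetic interest because, by Faltings' theorem, they force the points of low degree on a curve to be finite in number \cite{Frey}. Hyperbolic geometry is one of the main sources of such bounds. Yang and Yau \cite{YY} and Li and Yau \cite{LY}, extending an argument of Hersch \cite{Hersch}, proved that
\[
\lambda_1(X)\,|X|\le 8\pi\gon X.
\]
Zograf \cite{Zograf} and Abramovich \cite{Abr} applied inequalities of this kind to modular curves, and Ellenberg, Hall and Kowalski \cite{EHK} applied them to families of covers with expanding Schreier graphs. These results depend on a lower bound for the first eigenvalue $\lambda_1$, which is global information.

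It is natural to ask what the local geometry alone says about the gonality. Hyperelliptic curves have bounded systole, by work of Bavard \cite{Bavard}. For a general closed surface, Hwang and To \cite{HT} estimated the volume of curves near the diagonal of $X\times X$, and their estimate gives
\begin{equation}\label{eq:HT}
\gon X\gg e^{\rho/2}.
\end{equation}
This leaves two questions. First, the genus $g$ satisfies $g\gg e^\rho$, since $X$ contains an embedded ball of radius $\rho$. One would like to know whether the gonality obeys a bound with the same exponent. Second, \eqref{eq:HT} gives nothing once $X$ has a single short geodesic, and the maximum of $\inj$ is unbounded even on hyperelliptic curves. One would like to know how much of a curve of given gonality can be thick.

We answer the first question affirmatively, and for the second we find the exact order of magnitude in $R$.

\begin{theorem}\label{thm:main}
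There is an absolute constant $C$ for which the following hold.
\begin{enumerate}
\item If $\gon X=d$, then for every $R>0$ we have
\[
\frac{|X_R|}{|X|}\le C\,d\log(2d)\,e^{-R}.
\]
If $R\ge2\log d$, then the factor $\log(2d)$ can be omitted.
\item For every $d\ge2$ and $R>0$ there are closed surfaces of gonality $d$ and arbitrarily large genus with
\[
\frac{|X_R|}{|X|}\ge\frac14\,e^{-R}.
\]
\item If $X$ is a closed surface of injectivity radius $\rho$, then
\[
\gon X\ge\frac{\cosh\rho-1}{41\rho}.
\]
\end{enumerate}
\end{theorem}

Thus the largest possible proportion of the $R$-thick part is $\asymp_d e^{-R}$. We do not determine its optimal dependence on $d$; see Remark~\ref{rem:limits}.

Part (3) says that a closed surface of gonality $d$ has systole at most $2\log d+2\log\log(2d)+O(1)$, where \eqref{eq:HT} gives $4\log d+O(1)$. For plane curves the latter is no better than the area bound $2\log g+O(1)$, which holds for all curves. We obtain the following.

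\begin{corollary}\label{cor:plane}
A smooth complex plane curve of genus $g\ge3$ has systole at most $\log g+2\log\log g+O(1)$ in its hyperbolic metric.
\end{corollary}

For comparison, Buser and Sarnak \cite{BS} constructed closed surfaces of arbitrarily large genus with systole at least $\frac43\log g-O(1)$. Part (1) has the following arithmetic consequence.

\begin{corollary}\label{cor:points}
There is an absolute constant $c>0$ with the following property. Suppose that $R\ge1$ and $|X_R|\ge\theta|X|$, where $\theta>0$. Then
\[
\gon X\ge 2c\,\theta\,e^R/R.
\]
If $\overline X$ has a model over a number field $K\subset\C$, then this model has only finitely many points of degree less than $c\,\theta e^R/R$ over $K$.
\end{corollary}

In particular, the gonality tends to infinity along every sequence that converges to $\HH$ in the sense of Benjamini and Schramm, that is, along which $|X_R|/|X|\to1$ for each $R$. For covers of a fixed curve, the hypothesis can be checked by counting fixed points of the monodromy; see Corollary~\ref{cor:covers}.

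The proof of the upper bounds uses functions pulled back from $\PP^1$, as in \cite{Hersch,YY,LY}. Their energy depends only on the degree of the map. Following Korevaar \cite{Kor} and Grigor'yan, Netrusov and Yau \cite{GNY}, we take them to be supported over annuli. We choose the annulus so that its preimage has less area than a ball of radius $R$, yet contains its share of the thick part. We then show that a function with such small support needs a lot of energy in order to equal $1$ on a subset of the thick part.

This last step controls the low spectrum by means of embedded balls, an idea that goes back to Huber \cite{Huber} and to DeGeorge and Wallach \cite{DW}. Variants of part (3), and the qualitative statement about Benjamini--Schramm convergence, could also be obtained by combining Korevaar's eigenvalue bounds with a count of small eigenvalues. Such a count is useful when most of $X$ is thick. Part (1) concerns the opposite situation as well, and for it we work with the spectral measure of a single small set. A graph-theoretic counterpart of part (3) is the bound of Chandran and Subramanian \cite{CS} for treewidth in terms of girth.

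\section{Background and previous results}\label{sec:background}

Here we fix notation and record the results used in the proof. We identify functions on $X$ with $\Gamma$-invariant functions on $\HH$. A ball $B(z,R)\subset\HH$ has area
\[
b(R)=2\pi(\cosh R-1),
\]
and $b(R)\ge e^R$ for $R\ge1$. All balls are open, so $B(z,R)$ injects into $X$ exactly when $z$ lies over $X_R$.

Let $\Delta\ge0$ be the self-adjoint Laplacian on $L^2(X)$. Its quadratic form is the \emph{energy}
\[
\En(u)=\int_X|\nabla u|^2.
\]
As $X$ is complete and has finite area, every bounded, locally Lipschitz function of finite energy belongs to the form domain $H^1(X)$. Let $f:\overline X\to\PP^1$ have degree $d$, and let $\varphi$ be a compactly supported Lipschitz function on $\C$, extended by $\varphi(\infty)=0$. By conformal invariance,
\begin{equation}\label{eq:energy}
\En(\varphi\circ f)=d\int_\C|\nabla\varphi|^2.
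\end{equation}

We will average over balls, using the operator
\[
A_Ru(z)=\frac1{b(R)}\int_{B(z,R)}u.
\]
It is self-adjoint, and it preserves positivity and integrals over $X$. By Selberg's theory of invariant integral operators (see \cite[Chapters 1 and 7]{Iwaniec}), we have $A_R=m_R(\Delta)$, where
\[
m_R(\lambda)=\frac{2\pi}{b(R)}\int_0^R\phi_\lambda(r)\sinh r\,dr.
\]
Here $\phi_\lambda$ is the radial eigenfunction on $\HH$ with eigenvalue $\lambda$ and $\phi_\lambda(0)=1$.

\begin{lemma}\label{lem:multiplier}
Let $R>0$ and $\lambda\ge0$.
\begin{enumerate}
\item We have $0\le1-m_R(\lambda)\le\min\{2,R\lambda\}$.
\item If $0\le t\le\frac12$ and $\lambda\le t(1-t)$, then $m_R(\lambda)\ge e^{-tR}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\lambda=\tau(1-\tau)$ with $\tau\in[0,\frac12]$ or $\operatorname{Re}\tau=\frac12$. Then $\phi_\lambda(r)$ is the mean of $y^\tau$ over the hyperbolic circle of radius $r$ about $i$, where $y=\operatorname{Im}z$. The harmonic function $y$ has mean $1$ on this circle, so Jensen's inequality gives $|\phi_\lambda|\le1$. Integrating the equation
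\[
(\phi_\lambda'(r)\sinh r)'=-\lambda\phi_\lambda(r)\sinh r,
\]
we get $|\phi_\lambda'(r)|\le\lambda\tanh(r/2)\le\lambda$. Hence $0\le1-\phi_\lambda(r)\le\min\{2,r\lambda\}$, and (1) follows by averaging.

In (2) we have $0\le\tau\le t$. Since $y\ge e^{-r}$ on the circle, $\phi_\lambda(r)\ge e^{-tR}$ for all $r\le R$.
\end{proof}

The injectivity radius enters only through the next lemma.

\begin{lemma}\label{lem:embedded}
Let $u\ge0$ be integrable on $X$. The inequality
\[
A_Ru(x)\le\|u\|_1/b(R)
\]
holds for every $x\in X_R$. If $u$ vanishes outside $X_R$, then it holds for every $x\in X$.
\end{lemma}

\begin{proof}
Let $z$ lie over $x$. It is enough to show that the part of $B(z,R)$ on which $u\ne0$ injects into $X$. In the first case the whole ball does. In the second case, suppose that $w$ and $\gamma w$ both belong to this part. Then $w$ lies over $X_R$ and $\dist(w,\gamma w)<2R$, so $\gamma=1$.
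\end{proof}

By an \emph{annulus} in $\C$ we mean a set $\mathcal A=\{r_1\le|z-a|<r_2\}$ with $0\le r_1<r_2<\infty$. We write $2\mathcal A=\{r_1/2\le|z-a|<2r_2\}$. We need the following decomposition theorem, in the case of the Euclidean plane.

\begin{theorem}[{\cite[Theorem 1.1]{GNY}}]\label{thm:GNY}
There is an absolute constant $c_0>0$ with the following property. Let $\nu$ be a nonzero finite Borel measure on $\C$ without atoms, and let $k\ge1$ be an integer. Then there are annuli $\mathcal A_1,\dots,\mathcal A_k$ such that the sets $2\mathcal A_i$ are pairwise disjoint and $\nu(\mathcal A_i)\ge c_0\,\nu(\C)/k$ for all $i$.
\end{theorem}

Finally, the passage to algebraic points rests on a consequence of Faltings' theorem.

\begin{theorem}[\cite{Frey}]\label{thm:Frey}
Let $Y$ be a smooth, projective, geometrically integral curve over a number field $K\subset\C$. If $Y$ has infinitely many points of degree at most $n$ over $K$, then $Y_\C$ has gonality at most $2n$.
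\end{theorem}

\section{Constructing curves with a large thick part}\label{sec:examples}

We begin with the lower bound. Fix $d\ge2$ and let $n>2d$ be a multiple of $d$. Let $Y_n$ be the smooth projective curve with affine equation
\[
y^d=x^n-1.
\]
It has genus $(d-1)(n-2)/2\ge2$, and we give it its hyperbolic metric.

\begin{lemma}\label{lem:gonality}
The curve $Y_n$ has gonality $d$.
\end{lemma}

\begin{proof}
The function $x$ has degree $d$. Suppose that $\psi$ is a nonconstant function of degree $e<d$. The extension $\C(x,y)/\C(x)$ is cyclic, so $\C(x,\psi)=\C(x,w)$, where $w=y^{d/m}$ for some $m\mid d$. We have $m>1$, since the degree of a function in $\C(x)$ is divisible by $d$.

The curve $w^m=x^n-1$ has genus $(m-1)(n-2)/2$. Its function field is generated by $x$ and $\psi$, which have degrees $m$ and at most $e$ on it. Riemann's inequality \cite[Corollary 3.11.4]{Sti} now gives
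\[
(m-1)(n-2)/2\le(m-1)(e-1).
\]
Hence $n\le2e<2d$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:examples}
For every $R>0$ we have
\[
\liminf_{n\to\infty}\frac{|(Y_n)_R|}{|Y_n|}\ge\frac{e^{-R}}{\pi}.
\]
\end{proposition}

\begin{proof}
The map $x^n:Y_n\to\PP^1$ is a Galois cover, branched over $0,1,\infty$ with indices $n,d,n$. The preimage of $\PP^1(\R)$ therefore divides $Y_n$ into geodesic triangles with angles $\pi/n,\pi/d,\pi/n$. The preimage of $\PP^1\setminus[1,\infty]$ has $d$ components. Each of them is an embedded open polygon, made up of the $2n$ triangles around one of the points over $0$.

Let $h$ be the length of the altitude drawn from the vertex over $0$ in one of the triangles. No angle is obtuse, so the altitude meets the opposite side. It cuts off a right triangle with angle $\pi/n$ at the vertex over $\infty$ and angle $\alpha\le\pi/n$ at the vertex over $0$. Hyperbolic trigonometry gives $\cosh h\sin\alpha=\cos(\pi/n)$, so
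\[
\cosh h\ge\cot(\pi/n).
\]

Each polygon contains the ball of radius $h$ about its center. For $n$ large we have $h>R$, and the $d$ concentric balls of radius $h-R$ are disjoint subsets of $(Y_n)_R$. By the Gauss--Bonnet theorem, $|Y_n|<2\pi dn$. Using $\cosh(h-R)\ge e^{-R}\cosh h$, we conclude that
\[
\frac{|(Y_n)_R|}{|Y_n|}\ge\frac{d\,b(h-R)}{2\pi dn}\ge\frac{e^{-R}\cot(\pi/n)-1}{n}.
\]
The right-hand side tends to $e^{-R}/\pi$.
\end{proof}

\section{Bounding the thick part}\label{sec:upper}

We turn to the upper bounds. Throughout this section $d=\gon X$, and $f:\overline X\to\PP^1$ is a map of degree $d$.

\subsection{The capacity estimate}

The following inequality makes no use of $f$. Its constant stays bounded when the area of $S$ is at most a fixed power, less than $1$, of $b(R)$. This is what gives the sharp dependence on $R$.

\begin{proposition}\label{prop:capacity}
Let $u\in H^1(X)$ satisfy $0\le u\le1$ and $|\{u>0\}|\le b(R)/2$. Let $S\subseteq X_R$ be a set of area $s>0$ on which $u=1$, and put $L=\log(b(R)/s)$. Then $L\ge\log2$ and
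\[
s\le136\Bigl(1+\frac RL\Bigr)\En(u).
\]
\end{proposition}

\begin{proof}
The first claim holds because $S\subseteq\{u>0\}$. Write $A=A_R$ and $m=m_R$. Since $\|u\|_1\le b(R)/2$, Lemma~\ref{lem:embedded} gives $Au\le\frac12$ on $S$. Therefore
\[
\langle u-Au,\one_S\rangle\ge s/2.
\]
Let $\mu$ be the spectral measure of $\one_S$ for $\Delta$, which has total mass $s$. The spectral theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:duality}
\frac{s^2}4\le\En(u)\cdot I,\qquad\text{where}\quad I=\int_{\lambda>0}\frac{(1-m(\lambda))^2}{\lambda}\,d\mu(\lambda).
\end{equation}
The eigenvalue $0$ does not contribute, as $m(0)=1$. By Lemma~\ref{lem:multiplier}(1), the integrand is at most $\min\{2R,4/\lambda\}$.

We next show that $\mu$ has little mass near $0$. Put
\[
t=\min\Bigl\{\frac12,\frac L{4R}\Bigr\},\qquad\lambda_0=t(1-t)\ge\frac t2.
\]
Lemma~\ref{lem:multiplier}(2) and the second part of Lemma~\ref{lem:embedded} give
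\[
e^{-2tR}\mu([0,\lambda_0])\le\|A\one_S\|_2^2\le\|A\one_S\|_\infty\|A\one_S\|_1\le\frac{s^2}{b(R)}=se^{-L}.
\]
Since $2tR\le L/2$, it follows that $\mu([0,\lambda_0])\le se^{-L/2}\le s/L$. Splitting the integral at $\lambda_0$, we find
\[
I\le\frac{2Rs}L+\frac{8s}t\le s\Bigl(16+\frac{34R}L\Bigr).
\]
Substituting this into \eqref{eq:duality} finishes the proof.
\end{proof}

\subsection{The test functions}

We now use $f$ to produce a function to which Proposition~\ref{prop:capacity} applies. The annuli are chosen with respect to the area of the thick part, and the total area is used only to select one of them.

\begin{proposition}\label{prop:test}
Suppose that $|X_R|>0$. There is a function $u\in H^1(X)$ with $0\le u\le1$ such that
\[
|\{u>0\}|\le\frac{b(R)}2,\qquad\En(u)\le19d,\qquad|X_R\cap\{u=1\}|\ge\frac{c_0}3\,b(R)\,\frac{|X_R|}{|X|}.
\]
\end{proposition}

\begin{proof}
As $X_R$ is nonempty, we have $|X|\ge b(R)$. The integer $k=\lceil2|X|/b(R)\rceil$ is therefore at most $3|X|/b(R)$. The fibers of $f$ are finite, so the measure
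\[
\nu(U)=|X_R\cap f^{-1}(U)|
\]
on $\C$ has no atoms and has total mass $|X_R|$. Apply Theorem~\ref{thm:GNY} to $\nu$ and $k$. The $k$ sets $f^{-1}(2\mathcal A_i)$ are disjoint, so one of the annuli, say $\mathcal A=\{r_1\le|z-a|<r_2\}$, satisfies
\[
|f^{-1}(2\mathcal A)|\le\frac{|X|}k\le\frac{b(R)}2,\qquad\nu(\mathcal A)\ge\frac{c_0|X_R|}k\ge\frac{c_0}3\,b(R)\,\frac{|X_R|}{|X|}.
\]

Let $\varphi$ be the continuous function that equals $1$ on $\mathcal A$, vanishes outside $2\mathcal A$, and is an affine function of $\log|z-a|$ on each of the two rings in between. The inner ring is absent when $r_1=0$. Each ring contributes $2\pi/\log2$ to $\int|\nabla\varphi|^2$. By \eqref{eq:energy}, the function $u=\varphi\circ f$ has energy at most $4\pi d/\log2<19d$. The other two properties follow from the choice of $\mathcal A$.
\end{proof}

\subsection{The case $X=X_\rho$}

When the whole surface is thick, a disc can take the place of the annulus. This avoids Theorem~\ref{thm:GNY} and gives an explicit constant.

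\begin{proposition}\label{prop:systole}
If $X$ is a closed surface of injectivity radius $\rho$, then
\[
d\ge\frac{\log2}{28}\cdot\frac{\cosh\rho-1}{\rho}.
\]
\end{proposition}

\begin{proof}
Put $v=b(\rho)/14$, so that $v<|X|$. The measure $\nu(U)=|f^{-1}(U)|$ on $\C$ is finite and absolutely continuous with respect to Lebesgue measure. Hence the largest mass $M(r)$ of a Euclidean disc of radius $r$ is attained and depends continuously on $r$. It tends to $0$ as $r\to0$ and to $|X|$ as $r\to\infty$. Choose $r$ with $M(r)=v$, and a disc $D$ of radius $r$ with $\nu(D)=v$. The concentric disc $2D$ of radius $2r$ is covered by seven closed discs of radius $r$, so $\nu(2D)\le7v=b(\rho)/2$.

Define $\varphi$ as in the previous proof, equal to $1$ on $D$ and to $0$ outside $2D$, and put $u=\varphi\circ f$. Then
\[
\|u\|_2^2\ge v,\qquad|\{u>0\}|\le\frac{b(\rho)}2,\qquad\En(u)=\frac{2\pi d}{\log2}.
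\]
Lemma~\ref{lem:embedded} and the Cauchy--Schwarz inequality give
\[
\langle A_\rho u,u\rangle\le\frac{\|u\|_1^2}{b(\rho)}\le\frac12\|u\|_2^2.
\]
Combining this with Lemma~\ref{lem:multiplier}(1), we obtain
\[
\frac{b(\rho)}{28}\le\frac12\|u\|_2^2\le\langle u-A_\rho u,u\rangle\le\rho\,\En(u)=\frac{2\pi\rho\,d}{\log2},
\]
which is the stated inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:proof}

Part (2) follows from Lemma~\ref{lem:gonality} and Proposition~\ref{prop:examples}, since $\pi<4$. Part (3) follows from Proposition~\ref{prop:systole}, since $28/\log2<41$.

For part (1) we may assume that $|X_R|>0$. We may also assume that $R\ge1$, as otherwise both bounds are trivial for $C$ large. Take $u$ from Proposition~\ref{prop:test}, and let $s$ be the area of $S=X_R\cap\{u=1\}$. Since $b(R)\ge e^R$, we have
\begin{equation}\label{eq:reduce}
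\frac{|X_R|}{|X|}\le\frac3{c_0}\,s\,e^{-R},
\end{equation}
so it remains to bound $s$. With $C_1=136\cdot19$, Proposition~\ref{prop:capacity} gives
\[
s\le C_1d\Bigl(1+\frac RL\Bigr),\qquad L\ge\max\{\log2,\ R-\log s\}.
\]

If $s\le e^{2R/3}$, then $L\ge R/3$ and $s\le4C_1d$. Otherwise we use $L\ge\log2$ and obtain
\begin{equation}\label{eq:large}
e^{2R/3}<s\le3C_1dR.
\end{equation}
As $R\le3e^{R/6}$, this forces $R\le2\log(9C_1d)$, and hence $s\ll d\log(2d)$. If moreover $R\ge2\log d$, then \eqref{eq:large} gives $e^{R/6}<3C_1R$. In that case $R$ is bounded by an absolute constant, and $s\ll d$. Together with \eqref{eq:reduce}, these estimates prove both assertions of part (1). The proof of Theorem~\ref{thm:main} is complete.

\begin{proof}[Proof of Corollary \ref{cor:plane}]
A smooth plane curve of degree $n$ has genus $(n-1)(n-2)/2$. Projection from one of its points shows that its gonality is at most $n-1\ll\sqrt g$. By Theorem~\ref{thm:main}(3), we have $\cosh\rho-1\ll\rho\sqrt g$. Hence $\rho\le\frac12\log g+\log\log g+O(1)$, and $\sys X=2\rho$.
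\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:points}]
Let $d=\gon X$, and note that $\theta\le1$. If $d\ge e^R$, then the gonality bound holds for any $c\le\frac12$. Otherwise $\log(2d)\le2R$, and Theorem~\ref{thm:main}(1) gives $\theta\le2CdRe^{-R}$. We may thus take $c=\min\{\frac12,\frac1{4C}\}$. The statement about points follows from Theorem~\ref{thm:Frey}.
\end{proof}

We end with a form of the bound that is suited to covers, including those that are not Galois.

\begin{corollary}\label{cor:covers}
Let $\Gamma_0\subset\PSL_2(\R)$ be a lattice and let $o\in\HH$. There are constants $a,c_1>0$ with the following property. Let $\Gamma\subseteq\Gamma_0$ have finite index, and let $R\ge1$. Suppose that every $\gamma\ne1$ in $\Gamma_0$ with $\dist(o,\gamma o)\le2R+a$ fixes at most a proportion $c_1e^{-2R}$ of the cosets $\Gamma\backslash\Gamma_0$. Then
\[
\gon(\Gamma\backslash\HH)\ge c_1e^R/R.
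\]
\end{corollary}

\begin{proof}
Choose a fundamental domain $\mathcal F$ for $\Gamma_0$ and a bounded subset $\mathcal K\subseteq\mathcal F$ with $|\mathcal K|\ge|\mathcal F|/2$. Take $a$ such that $\mathcal K\subseteq B(o,a/2)$. Up to a null set, $X=\Gamma\backslash\HH$ is the disjoint union of the images of the sets $\eta\mathcal F$, where $\eta$ runs over representatives of $\Gamma\backslash\Gamma_0$.

Suppose that $z\in\mathcal K$ and that $\eta z$ does not lie over $X_R$. Then $\dist(\eta z,\gamma'\eta z)<2R$ for some $\gamma'\ne1$ in $\Gamma$. The element $\gamma=\eta^{-1}\gamma'\eta$ fixes the coset $\Gamma\eta$ and satisfies $\dist(o,\gamma o)\le2R+a$. By comparing areas, the number of elements of $\Gamma_0$ satisfying this inequality is at most $C_0e^{2R}$, with $C_0$ independent of $R$ and $\Gamma$.

If $c_1\le1/(2C_0)$, it follows that $\eta\mathcal K$ lies over $X_R$ for at least half of the cosets. Hence $|X_R|\ge|X|/4$. Corollary~\ref{cor:points} now gives the result, provided that we also take $c_1\le c/2$.
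\end{proof}

\begin{remark}\label{rem:limits}
The optimal power of $d$ in Theorem~\ref{thm:main}(1) is not determined here. Suppose that $|X_R|\ll d^\alpha e^{-R}|X|$ holds for all $X$ and $R$. Taking $R=\rho$ and using $d\le(g+3)/2$, we would get
\[
\sys X\le2\alpha\log g+O(1)
\]
for every closed surface. The examples of Buser and Sarnak \cite{BS} therefore show that $\alpha\ge\frac23$, while our theorem allows every $\alpha>1$. Any value $\alpha<1$ would lower the leading constant in the area bound for the systole, which to our knowledge is an open problem. The same obstacle applies to replacing $e^\rho$ in part (3) by $e^{\beta\rho}$ with $\beta>1$.
\end{remark}

\end{document}
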